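\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\X}{\mathcal{X}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Bun}{\operatorname{Bun}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\dR}{\textup{dR}}
\newcommand{\Ho}{\textup{H}}
\newcommand{\gen}{\textup{gen}}
\begin{document}
\title{De Rham cohomology of moduli stacks of $G$-bundles\\ at torsion and non-torsion primes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

Let $G$ be a connected reductive group over an algebraically closed field $k$ of characteristic $p>0$. A smooth algebraic stack $X$ over $k$ has Hodge cohomology groups $H^i(X,\Omega^j)$ and de Rham cohomology groups $H^n_{\dR}(X)$ \cite{Tot}. Put $H^n_{\Ho}(X)=\oplus_{i+j=n}H^i(X,\Omega^j)$. The two theories are related by the Hodge spectral sequence
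$$E_1^{j,i}=H^i(X,\Omega^j)\Rightarrow H^{i+j}_{\dR}(X).$$

For $X=BG$ and $p$ not a torsion prime of $G$, Totaro showed that both theories agree with $H^*(BG_{\mathbb C},k)$ \cite[Theorem 9.2]{Tot}. At the torsion prime $2$, they were computed by Totaro for $SO(n)$, by Primozic \cite{Pri} for $G_2$ and for $\textup{Spin}(n)$ with $n\le 11$, and by Kubrak and Scavia \cite{KS} for some adjoint groups. In all these examples the spectral sequence degenerates, and de Rham cohomology is at least as large as singular cohomology. Both statements are now known for every $G$. The first is due to Petrov \cite{Pet}, and the second to Kubrak and Prikhodko \cite{KP}.

Let $C$ be a smooth projective connected curve of genus $g$ over $k$, and let $\X$ be a connected component of the stack $\Bun_G$ of $G$-bundles on $C$. The neutral component has $BG$ as a retract. Over $\mathbb C$, the rational cohomology of $\X$ was computed by Atiyah and Bott \cite{AB}, and its Hodge theory was developed by Teleman \cite{Tel}; see also \cite{LS}. In characteristic $p$, its $\ell$-adic cohomology is known by Heinloth--Schmitt \cite{HS} and Gaitsgory--Lurie \cite{GL}. These results do not determine Hodge or de Rham cohomology in characteristic $p$, which are not homotopy invariant and which detect $p$-torsion.

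In this paper, we prove three theorems about the Hodge and de Rham cohomology of $\X$. The first extends Totaro's theorem to $\Bun_G$. Let $d_1,\dots,d_r$ be the fundamental degrees of $G$. If $p$ is not a torsion prime, then for every curve $C$ the Hodge spectral sequence of $\X$ degenerates, and
\begin{equation}\label{AB}
\sum_{i,j}\dim H^i(\X,\Omega^j)\,u^jv^i=
\prod_{s=1}^r\frac{(1+u^{d_s}v^{d_s-1})^g(1+u^{d_s-1}v^{d_s})^g}{1-(uv)^{d_s}}
\prod_{d_s>1}\frac1{1-(uv)^{d_s-1}}
\end{equation}
(Theorem \ref{thmA}). The hypothesis is sharp: at every torsion prime, (\ref{AB}) fails for the neutral component.

The second extends Petrov's theorem. If $C$ is ordinary, as a general curve is, then the Hodge spectral sequence of $\X$ degenerates for every $G$ and every $p$, torsion primes included. Moreover, there is a canonical isomorphism of graded rings
$$H^*_{\dR}(\X)\cong H^*_{\Ho}(\X)$$
(Theorem \ref{thmB}).

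The third shows that the two hypotheses cannot both be dropped. For every prime $p$, the Hodge spectral sequence of $\Bun_{PGL(p)}$ does not degenerate when the $a$-number of $C$ is large (Theorem \ref{thmC}), although this stack lifts to the Witt vectors. We also find that, for large $g$, its de Rham Betti numbers have a higher order of growth than its singular Betti numbers mod $p$. For a torsion prime and a non-ordinary curve, we do not decide degeneration beyond this case.

All three results use the uniformization of $\Bun_G$ by affine Grassmannians, the third through the first. Uniformization was used to study the cohomology and motive of $\Bun_G$ in \cite{BGL,AD,Gai,GL}. Here we cannot invert $p$, so inseparable points of the curve have to be taken into account. Section 2 gives a cell decomposition which does this.

\section{Preliminaries}

In this section, we fix notation and recall the results that we use. A variety is a reduced quasi-projective $k$-scheme. A stratification is a finite filtration by closed subsets, and its strata are the successive differences. Fix a maximal torus and a Borel subgroup $T\subset B\subset G$, a point $x\in C(k)$, and a prime $\ell\ne p$. Let $b_n$ be the coefficient of $t^n$ in the right side of (\ref{AB}) at $u=v=t$.

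The prime $p$ is a torsion prime if it divides the order of $\pi_1$ of the derived group of $G$, or if $G$ has a simple factor of one of these types: $B_n$ ($n\ge3$), $D_n$ ($n\ge 4$) or $G_2$ with $p=2$; $F_4$, $E_6$ or $E_7$ with $p\le3$; $E_8$ with $p\le5$.

Let $Z\Omega^j$ and $B\Omega^j$ be the sheaves of closed and exact forms. On smooth schemes, the Cartier isomorphism gives exact sequences
\begin{equation}\label{cartier}
0\to Z\Omega^j\to\Omega^j\to B\Omega^{j+1}\to0,\qquad 0\to B\Omega^j\to Z\Omega^j\to\Omega^j\to0 .
\end{equation}
In Sections 1 and 3, an undecorated $H^*$ stands for either Hodge cohomology or $\mathbb Q_\ell$-cohomology. Removing a closed substack of codimension $>n+1$ from a smooth stack does not change $H^{\le n}$.

\begin{proposition}\label{approx}
Fix $n$. For every sufficiently large quasi-compact open $U\subset\X$, there is a smooth variety $Y$, open in a projective bundle over $U$ with hyperplane class $h$, such that:
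\begin{enumerate}
\item[(a)] $H^*(Y)=H^*(\X)[h]$ in degrees $\le n$;
\item[(b)] $CH^*(U\times P)[h]\to CH^*(Y\times P)$ is onto for every smooth projective $P$.
\end{enumerate}
We can choose $Y$ so that a given map from a projective variety to $U$ lifts to $Y$.
\end{proposition}

\begin{proof}
The codimension of $\X-U$ tends to infinity as $U$ grows \cite{BD,HS}. Using Quot schemes, write $U=[R/GL(m)]$ for a linearized action on a variety $R$. Let $V$ be the associated rank $m$ bundle on $U$. Let $Y\subset\mathbb P(V^{\oplus s}\oplus\cO^{\oplus s})$ consist of the lines $(v_1,\dots,v_s,c)$ such that the $v_i$ span $V$ and $c\ne0$. This is a bundle with fiber $R$ over the product of a Grassmannian and $\mathbb P^{s-1}$, so it is a variety. Its complement has codimension at least $s-m+1$. For large $s$, (a) and (b) follow from the projective bundle formula and localization. To lift a map from a projective variety, choose a line bundle $L$ on it such that $L$ and $V\otimes L$ are globally generated.
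\end{proof}

We call $Y$ an approximation over $U$. The next result is standard for $\ell$-adic cohomology. For Hodge cohomology it is due to Chatzistamatiou and R\"ulling \cite{CR}.

\begin{theorem}\label{CR}
On smooth varieties there are cycle classes in $H^*$ with supports. They are compatible with pullback, with products, and with pushforward along maps proper on the support, and the projection formula holds. Hence a cycle on $Y\times Y'$ which is proper over $Y$ defines a map $H^*(Y')\to H^*(Y)$. This map depends only on the class of the cycle in the Chow group of a closed subset proper over $Y$, and the construction respects composition.
\end{theorem}

It follows that, for $P$ smooth projective, a class in $CH^*(U\times P)$ defines a map $H^*(P)\to H^*(\X)$ in target degrees $\le n$. Indeed, its pullbacks to two approximations $Y,Y'$ define maps to $H^*(\X)[h]$ and $H^*(\X)[h']$. These agree in $H^*(Y\times_{\X}Y')=H^*(\X)[h,h']$.

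For $q$ a power of $p$, let $C\to C_q$ be the relative Frobenius map of degree $q$. A \emph{symmetric product} is a finite product of varieties $\Sym^nC_q$.

\begin{proposition}\label{sym}
(a) If $C$ is ordinary and $P$ is a symmetric product, then $H^*(P,B\Omega^j)=0$ for all $j$.

(b) Let $P_a$ be finitely many symmetric products. Consider an endomorphism of $\oplus_aH^{n-2r_a}(P_a)$ given by algebraic cycles. Its characteristic polynomial on $\ell$-adic cohomology has integer coefficients, and reduces mod $p$ to its characteristic polynomial on Hodge cohomology.
\end{proposition}

\begin{proof}
For $N\ge n$, the inclusion $\Sym^nC\subset\Sym^NC$ is split by an integral correspondence \cite{Col}. For large $N$, $\Sym^NC$ is a projective bundle over the Jacobian. So a symmetric product has torsion-free crystalline cohomology and a degenerate Hodge spectral sequence. If $C$ is ordinary, its Newton and Hodge polygons agree, and (a) follows from \cite[\S7]{BK}. In (b), the $\ell$-adic and crystalline polynomials are integral and equal, by \cite{KM} and specialization. Now reduce mod $p$ and take the graded pieces of the Hodge filtration.
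\end{proof}

\begin{proposition}\label{ladic}
We have $\dim H^n(\X,\mathbb Q_\ell)\le b_n$.
\end{proposition}

\begin{proof}
Equality holds for simply connected $G$ \cite{HS,GL} and for tori. In general, consider bundles with a $B$-reduction at $x$. The components of this stack are all isomorphic, by Hecke modifications of length zero. They are $G/B$-bundles over the components of $\Bun_G$, so the latter all have the same Betti numbers. Let $\widetilde G\to G$ be a central isogeny with kernel $\Delta$, where $\widetilde G$ is the product of a torus and a simply connected group. The map on neutral components is a torsor under $\Bun_\Delta$, which is the product of $B\Delta$ and a finite group scheme. So pullback along it is injective on $\mathbb Q_\ell$-cohomology.
\end{proof}

The last result we need is due to Elmanto and Morrow \cite{EM}. It does not assume resolution of singularities.

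\begin{theorem}\label{EM}
Let $E^j$ be the cdh sheafification of the shifted syntomic complex $\mathbb F_p(j)^{\textup{syn}}[j]$. Then $E^j(X)=R\Gamma_{\textup{\'et}}(X,\Omega^j_{\log})$ for $X$ smooth over $k$. The $E^j$ satisfy the projective bundle formula on all $k$-schemes of finite type.
\end{theorem}

\section{Affine Grassmannians}

Let $\Gr_n$ be the Beilinson--Drinfeld Grassmannian over $\Sym^nC$. It classifies a divisor $D$, a $G$-bundle $\mathcal E$, and a trivialization of $\mathcal E$ away from $D$. Fix an embedding $G\subset SL(V)$. Let $\Gr_{n,N}$ be the reduced locus where $V(-ND)\subset V_{\mathcal E}\subset V(ND)$. These are projective varieties, and they exhaust $\Gr_n$ up to nilpotents.

A \emph{variety over the curve} is a variety with a map to some $C_q$. We may always increase $q$ by composing with Frobenius. Given such varieties $Z_1,\dots,Z_s$, take the open subset of $\prod Z_i^{n_i}$ where all coordinates have distinct images in the curve. Its quotient by $\prod S_{n_i}$ is the \emph{configuration space} $\Conf(Z_1^{n_1},\dots,Z_s^{n_s})$.

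An \emph{affine bundle} is a finite composite of torsors under vector bundles. A \emph{cell} is an affine bundle over some $C_q$. A \emph{finite bijection} is a finite map which is bijective on $K$-points for every field $K$. The following facts are immediate.
\begin{enumerate}
\item[(C1)] A configuration space of cells is an affine bundle over a configuration space of curves $C_q$. The latter is open in a symmetric product.
\item[(C2)] Finite bijections over the curve induce finite bijections of configuration spaces.
\item[(C3)] If $Z'\subset Z$ is closed with complement $Z''$, then $\Conf(Z^n,\dots)$ is stratified by the spaces $\Conf(Z'^{\,n'},Z''^{\,n''},\dots)$ with $n'+n''=n$.
\end{enumerate}
Call $Z$ \emph{elementary} if there is a finite bijection $Q-Q'\to Z$ over the curve, where $Q$ is a cell and $Q'\subset Q$ is either empty or a closed subvariety which is a cell.

\begin{proposition}\label{cells}
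$\Gr_{n,N}$ is stratified by configuration spaces of elementary varieties.
\end{proposition}

\begin{proof}
A geometric point of $\Gr_n$ has a divisor $\sum m_ix_i$ with distinct $x_i$. At $x_i$ it lies in the Iwahori orbit of $t^{\mu_i}$ for a unique cocharacter $\mu_i$ of $T$, where $t$ is a uniformizer. Call the multiset $\{(m_i,\mu_i)\}$ its type. Then $\Gr_{n,N}$ is the union of the points of finitely many types. Order these first by the partition $(m_i)$ and then by the total dimension of the orbits. This gives a stratification. One checks this after pulling back to ordered configurations $(x_i)$, where the family of orbits is locally constant.

Let $X_{m,\mu}\subset\Gr_m$ be the stratum of type $\{(m,\mu)\}$. For $y\in C_q$, let $\Delta_y\subset C$ be the fiber over $y$. If $q_0$ is the $p$-part of $m$, then $y\mapsto(m/q_0)\Delta_y$ identifies $C_{q_0}$ with the reduced small diagonal of $\Sym^mC$. So $X_{m,\mu}$ is a variety over the curve. Addition of disjoint divisors is \'etale, and the Grassmannian is a product over disjoint divisors. Hence every stratum is a configuration space of varieties $X_{m,\mu}$. By (C3), it remains to stratify $X_{m,\mu}$ by elementary varieties.

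Let $q$ be a power of $p$ dividing both $m$ and $\mu$. For $y\in C_q$, let $\widehat\cO$ be the completion of the curve along $\Delta_y$, and let $\pi$ be a local equation of $\Delta_y$. Let $I_q\subset G(\widehat\cO)$ consist of the elements which mod $\pi$ lie in the unipotent radical of $B$. Let $Q_q\to C_q$ be the family of orbits $I_q\cdot\pi^{\mu/q}$ in the Grassmannian of the divisor $(m/q)\Delta_y$.

Filter $I_q$ by the height of affine roots. This filtration is central. Its quotients are vector bundles on $C_q$, namely sums of pieces $\mathfrak g_\alpha\otimes\pi^s\widehat\cO/\pi^{s+1}\widehat\cO$ with $\alpha$ a root or zero. By the Iwahori factorization, the stabilizer of $\pi^{\mu/q}$ meets each quotient in a sum of some of these pieces. So $Q_q$ is a cell.

Pull back to $C$ and choose a local coordinate. Then $\pi=t^q$, and the families $Q_q$ become constant, with fibers the nested orbits
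$$I_1t^\mu\supset I_pt^\mu\supset I_{p^2}t^\mu\supset\cdots .$$
These are closed in $I_1t^\mu$, because orbits of a unipotent group on an affine variety are closed. Also, $Q_1$ is the reduced pullback of $X_{m,\mu}$ along $C\to C_{q_0}$. It follows that $Q_q$ is closed in $X_{m,\mu}\times_{C_{q_0}}C_q$. So $Q_q\to X_{m,\mu}$ is finite and radicial. Let $Z_q$ be its image, and put $Z_q=\emptyset$ for the remaining powers of $p$. Then $X_{m,\mu}=Z_1\supset Z_p\supset\cdots$. The preimage $Q_q'$ of $Z_{pq}$ in $Q_q$ is empty or is the cell $Q_{pq}\times_{C_{pq}}C_q$.

We claim that $Q_q-Q'_q\to Z_q-Z_{pq}$ is a finite bijection. We must lift a $K$-point $z$ of the target. Its divisor is supported at one closed point of $C_K$, which is purely inseparable of some degree $q'$. That point is $\Delta_y$ for some $y\in C_{q'}(K)$, and the corresponding ring $\widehat\cO$ is a complete discrete valuation ring. A generically trivial $G$-bundle over it has a $B$-reduction, so it is trivial. The Iwahori--Bruhat decomposition over its fraction field now puts $z$ in $I_{q'}(K)\pi^\nu$ for some $\nu$. Thus $\mu=q'\nu$ and $z\in Z_{q'}$, which forces $q'\le q$. The image of $y$ in $C_q(K)$ makes $z$ a $K$-point of $X_{m,\mu}\times_{C_{q_0}}C_q$. It lies in $Q_q$ because $z\in Z_q$.
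\end{proof}

\begin{corollary}\label{chow}
Let $X$ be a union of connected components of $\Gr_{n,N}$. There are finitely many symmetric products $P_a$ and projective varieties $\Gamma_a\to P_a\times X$ such that, for every smooth variety $Y$, the $\Gamma_a$ induce a surjection
$$\oplus_aCH_*(Y\times P_a)\to CH_*(Y\times X).$$
\end{corollary}

\begin{proof}
By (C1) and (C2), each stratum $X_a$ receives a finite bijection from an open subset $Q_a^\circ$ of an affine bundle over an open subset of a symmetric product $P_a$. Flat pullback followed by pushforward is therefore a surjection $CH_*(Y\times P_a)\to CH_*(Y\times X_a)$. Let $\Gamma_a$ be a projective compactification of $Q_a^\circ$ which maps to $P_a\times X$. The preimage of $X_a$ in $\Gamma_a$ is $Q_a^\circ$. So the induced map $CH_*(Y\times P_a)\to CH_*(Y\times\overline X_a)$ lifts the surjection above. The localization sequence finishes the proof.
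\end{proof}

\section{Non-torsion primes}

\begin{theorem}\label{thmA}
If $p$ is not a torsion prime of $G$, then (\ref{AB}) holds and the Hodge spectral sequence of $\X$ degenerates at $E_1$. If $p$ is a torsion prime, then (\ref{AB}) fails for the neutral component.
\end{theorem}

We start with a lower bound. As in \cite{HS}, it comes from restricting the Atiyah--Bott classes to $\Bun_T$.

\begin{lemma}\label{lower}
For every $p$, the left side of (\ref{AB}) is at least the right side, coefficient by coefficient, and $\dim H^n_{\dR}(\X)\ge b_n$. If $p$ is a torsion prime and $\X$ is the neutral component, the first inequality is strict for some coefficient.
\end{lemma}

\begin{proof}
Lift $C$, $G$ and $\X$ to the Witt ring $W$. Let $M$ be a Hodge or de Rham cohomology group of $\X_W$ over $W$. Then $M/pM$ embeds in the corresponding group for $\X$. So it suffices to map $M$ to a finite free $W$-module with image of the required rank.

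Choose $f_s\in\cO(\mathfrak g_W)^G$ of degrees $d_s$ which generate after inverting $p$, taking those with $d_s>1$ from the adjoint group. They define classes on $BG$ in both theories \cite{Tot}. Pull them back to $C\times\X$ over $W$, and take K\"unneth components along $C$. Omit the $H^2(C)$-component when $d_s=1$. The free graded-commutative $W[1/p]$-algebra $\mathcal A$ on these components has the series (\ref{AB}).

Restrict to the components $\Bun_T^\lambda$ mapping to $\X$, where $\lambda$ runs over a coset of the coroot lattice. Each is the product of $BT$ and an abelian scheme, so its cohomology is finite free in each degree. The first Chern class of the universal $T$-bundle is $z+\sum\alpha_i\xi_i+\omega\lambda$, where $1,\alpha_i,\omega$ is a basis of the cohomology of $C$. The coordinates of $z$ and the $\xi_i$ freely generate the cohomology of $\Bun_T^\lambda$. The components of $f_s$ restrict to
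$$f_s(z),\qquad (df_s)_z(\xi_i),\qquad (df_s)_z(\lambda)+(\text{terms quadratic in the }\xi_i).$$
The Jacobian of the $f_s$ is nonzero, and the $\lambda$ are Zariski dense in their affine span. So $\mathcal A$ injects into the product over $\lambda$ of the rational cohomology rings of the $\Bun_T^\lambda$. In each degree finitely many $\lambda$ suffice. This proves the inequalities.

If $p$ is a torsion prime, then $H^{>0}(G,\cO(\mathfrak g))\ne0$ \cite[Theorem 9.1]{Tot}. This group vanishes in characteristic $0$. Since $H^i(BG,\Omega^j)=H^{i-j}(G,\Sym^j\mathfrak g^*)$, the Hodge cohomology of $BG_W$ has nonzero $p$-torsion. So does that of the neutral component, of which $BG_W$ is a retract. This torsion contributes to the Hodge cohomology of $\X$ in addition to the groups $M/pM$.
\end{proof}

The next lemma is where the hypothesis on $p$ is used. It is a variant of Serre's refinement of Steinberg's theorem \cite[\S4.4]{Ser}.

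\begin{lemma}\label{galois}
Assume that $p$ is not a torsion prime. Let $K\supset k$ be a field and $\mathcal E$ a $G$-bundle on $C_K$. Then $\mathcal E$ has a $B$-reduction after a finite extension of $K$ of degree prime to $p$.
\end{lemma}

\begin{proof}
We may assume that the absolute Galois group of $K$ is pro-$p$. Then $L=K(C)$ has cohomological dimension $\le1$ at every prime other than $p$. It suffices to trivialize over $L$ the torsor induced by $\mathcal E$ under each simple factor $G_1$ of the adjoint group.

In types $A$ and $C$, this torsor is trivial if the associated central simple algebra is split. The Brauer group of $L$ is $p$-primary. Let $m$ be the order of $\pi_1$ of the derived group of $G$. The Brauer class is defined by a character $\chi$ of the center of the simply connected cover, and $m\chi$ is the pullback of a character of the center of $G$. Since the torsor comes from $G$, the class is killed by $m$. As $p\nmid m$, it is zero. In type $G_2$ we have $p\ne2$. So all quaternion algebras over $L$ split, and hence so do all octonion algebras.

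In the other types, we use that every torsor under a split semisimple group comes from a maximal torus $T'$ defined over $L$ (\cite[Theorem 11.1]{St}, \cite[8.6]{BS}). The group $H^1(L,T')$ has finite exponent. For a prime $l\neq p$, its quotient by $l$ embeds in $H^2(L,T'[l])=0$. So it is $p$-primary. To show that it vanishes, we may pass to an extension of degree prime to $p$. We can then assume that the Galois group acts on the character lattice $\Lambda$ through a Sylow $p$-subgroup $W_p$ of the Weyl group. By Hilbert's Theorem 90, it is enough that $\Lambda_{(p)}$ be a summand of a permutation module for $W_p$.

In types $B_n$ and $D_n$, $p$ is odd, $\Lambda_{(p)}=\mathbb Z_{(p)}^n$, and we can take $W_p\subset S_n$. In types $F$ and $E$, $W_p$ is trivial except for $(E_6,5)$, $(E_7,5)$, $(E_7,7)$ and $(E_8,7)$. In these cases $W_p$ has order $p$ and lies in the Weyl group of a subsystem $A_5\times A_1$, $A_7$, $A_7$, $A_8$ respectively. The root lattice of the subsystem has index prime to $p$ in $\Lambda$. Finally, the $p$-localized root lattice of $A_{n-1}$ is a summand of $\mathbb Z_{(p)}^n$ when $p\nmid n$.
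\end{proof}

A \emph{domain} in $C\times Z$ is an open subset which surjects onto $Z$.

\begin{lemma}\label{domain}
Let $Z$ be a variety. A $B$-bundle on a domain in $C\times Z$ is trivial on the complement of some relative effective Cartier divisor.
\end{lemma}

\begin{proof}
Let $\overline Z$ be a projective closure of $Z$. Cut out the complement of the domain in $C\times\overline Z$ by sections $s_i$ of an ample line bundle. Consider $s=\sum f_is_i$ with $f_i\in H^0(C,\cO(Nx))$. For each $z\in Z$, vanishing of $s$ on $C\times z$ imposes at least $h^0(\cO(Nx))$ conditions. So for large $N$, a general $s$ vanishes identically on no fiber over $Z$. Thus every domain contains an affine domain whose complement is a relative divisor. The same argument, applied to generating sections of a line bundle on an affine domain, trivializes that line bundle on a smaller domain. Since a $B$-bundle on an affine scheme reduces to $T$, the lemma follows.
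\end{proof}

\begin{lemma}\label{multi}
Assume that $p$ is not a torsion prime. Let $Y\to\Bun_G$ be a map from an integral variety. There is an integral variety $Z$ with a projective map $Z\to Y$, generically finite of degree prime to $p$, such that $Z\to\Bun_G$ lifts to some $\Gr_{n,N}$.
\end{lemma}

\begin{proof}
Let $\mathcal E$ be the bundle on $C\times Y$. Lemma \ref{galois} gives a section of $\mathcal E/B$ over $C_K$, where $K/k(Y)$ has degree prime to $p$. Let $Y_1$ be the normalization of $Y$ in $K$. Let $Z$ be the closure of this section in the relative Hilbert scheme of $\mathcal E/B$ over $Y_1$. Every fiber of the universal curve $\Sigma\to Z$ has degree $1$ over $C$. So the proper surjection $\Sigma\to C\times Z$ is a closed immersion, hence an isomorphism, near the generic point of each fiber $C\times z$. This gives a $B$-reduction on a domain, and Lemma \ref{domain} applies.
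\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Assume that $p$ is not a torsion prime, and fix $n$. By Lemma \ref{lower} and Proposition \ref{ladic}, it is enough to prove that
\begin{equation}\label{equal}
\dim H^n_{\Ho}(\X)=\dim H^n(\X,\mathbb Q_\ell).
\end{equation}
Indeed, this gives $b_n\le\dim H^n_{\dR}(\X)\le\dim H^n_{\Ho}(\X)\le b_n$.

Choose an approximation $Y$ over some $U$. Lemma \ref{multi} gives $Z\to Y$ of degree $m$ prime to $p$, and a map $Z\to X$ over $\X$ with $X$ as in Corollary \ref{chow}. That corollary gives an equation
\begin{equation}\label{decomp}
[Z]=\sum_a(\Gamma_a)_*\gamma_a\quad\text{in }CH_{\dim Y}(Y\times X),\qquad\gamma_a\in CH_*(Y\times P_a).
\end{equation}
Choose $U'\supset U$ containing the image of $X$, and an approximation $Y'$ over $U'$ to which $X$ lifts. Push (\ref{decomp}) forward to $Y\times Y'$. It then holds on a closed subset proper over $Y$.

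Put $r_a=\dim\Gamma_a-\dim P_a$ and $M=\oplus_aH^{n-2r_a}(P_a)$. By Theorem \ref{CR}, the $\Gamma_a$ define a map
$$\varphi:H^n(\X)\to H^n(Y')\to M,$$
and the $\gamma_a$ define a map $\psi:M\to H^n(Y)$. The composite $\psi\varphi$ is given by $[Z]$. Now $Z\to Y\times Y'$ factors through the smooth variety $Y\times_{\X}Y'$, on which the two pullbacks of a class $\alpha\in H^n(\X)$ agree. The projection formula gives $\psi\varphi(\alpha)=m\alpha|_Y$.

By Proposition \ref{approx}(b), we can write $\gamma_a=\sum_ih^i\gamma_{a,i}$ with $\gamma_{a,i}\in CH^*(U\times P_a)$. Extend these classes to $U'\times P_a$. They define maps $\psi_i:M\to H^{n-2i}(\X)$ with $\psi=\sum h^i\psi_i$. Comparing coefficients of $h^0$ gives $\psi_0\varphi=m$.

The endomorphism $e=\varphi\psi_0$ of $M$ is a composite of correspondences through $Y'$. So it is given by algebraic cycles on the $P_a\times P_b$, and these cycles are the same for both cohomology theories. In each theory, $e/m$ is an idempotent whose image is isomorphic to $H^n(\X)$. Since $p\nmid m$, Proposition \ref{sym}(b) shows that the two idempotents have the same rank. This proves (\ref{equal}).
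\end{proof}

\begin{corollary}\label{top}
Let $\X_{\textup{top}}$ be the corresponding component of the space of maps from a closed oriented surface of genus $g$ to $BG_{\mathbb C}$. If $p$ is not a torsion prime, then for all $n$,
$$\dim_kH^n_{\dR}(\X)=\dim_{\mathbb F_p}H^n(\X_{\textup{top}},\mathbb F_p).$$
\end{corollary}

\begin{proof}
The space $\X_{\textup{top}}$ fibers over $BG_{\mathbb C}$. The fiber is the total space of a principal fibration over $G_{\mathbb C}^{2g}$ with fiber $\Omega_0G_{\mathbb C}$. By the theorems of Borel and Bott, the product of the mod $p$ Poincar\'e series of these three spaces is $\sum b_nt^n$. So the right side is at most $b_n$. It is at least the rational Betti number, which is $b_n$ \cite{AB}.
\end{proof}

\section{Ordinary curves}

In this section, $G$ and $p$ are arbitrary and $C$ is ordinary.

\begin{theorem}\label{thmB}
We have $H^i(\X,B\Omega^j)=0$ for all $i$ and $j$. The Hodge spectral sequence of $\X$ degenerates at $E_1$, and there is a canonical isomorphism of graded rings $H^*_{\dR}(\X)\cong H^*_{\Ho}(\X)$.
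\end{theorem}

The varieties $\Gr_{n,N}$ are singular. So we first replace $B\Omega^j$ by a sheaf whose cohomology extends to singular schemes. For $X$ of finite type over $k$, put
$$\Phi^j(X)=\operatorname{cone}\Big(E^j(X\times\mathbb A^1)\to\varinjlim_{t\mapsto t^p}E^j(X\times\mathbb A^1)\Big).$$
By Theorem \ref{EM}, the $\Phi^j$ are cdh sheaves satisfying the projective bundle formula.

\begin{lemma}\label{R}
On smooth schemes, $\Phi^j=R\Gamma(-,\mathcal R^j)$ for an \'etale sheaf $\mathcal R^j$. This sheaf has a well-ordered exhaustive filtration whose first term and whose successive quotients are all isomorphic to $B\Omega^j$.
\end{lemma}

\begin{proof}
Let $0=B_0^j\subset B_1^j\subset\cdots\subset\Omega^j$ be the higher exact forms, with union $B^j_\infty$. Thus $B^j_1=B\Omega^j$, and the inverse Cartier operator $\mathsf C^{-1}$ identifies $B_r^j$ with $B^j_{r+1}/B^j_1$. It gives injections $\Omega^j/B^j_r\to\Omega^j/B^j_{r+1}$ with cokernel $B\Omega^{j+1}$. Let $\mathcal P^j\supset\Omega^j$ be the colimit of these injections.

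Let $R$ be a smooth $k$-algebra, and let $A$ be $R[t]$ or $R[t^{1/p^\infty}]$. Then $R\Gamma_{\textup{\'et}}(A,\Omega^j_{\log})$ is the complex
$$\mathsf C^{-1}-1:\Omega^j_A\to\Omega^j_A/B\Omega^j_A .$$
Grade forms by their weight in $t$. The parts of weight $0$ agree for the two rings. The rest is a direct sum, over $m>0$ prime to $p$, of the parts with weights $mp^r$. On each such part the map is injective, as one sees from the highest weight. Its cokernel is obtained by killing exact forms and identifying each form with its image under $\mathsf C^{-1}$.

For $R[t]$, the forms are $t^{mp^r}(\omega+\dlog t\wedge\eta)$ with $r\ge0$. For $r\ge1$, such a form is exact precisely when $\omega$ and $\eta$ are. For $r=0$, the exact forms are $t^m(d\eta+m\dlog t\wedge\eta)$. So the cokernel is
$$(\mathcal P^j\oplus\mathcal P^{j-1})/\{(d\eta,m\eta):\eta\in\Omega^{j-1}\}.$$
For $R[t^{1/p^\infty}]$, the forms are $t^{mp^r}\omega$ with $r\in\mathbb Z$, and the cokernel is $\mathcal P^j/B^j_\infty$. The map between the two cokernels is the projection. It is onto, and its kernel $\mathcal R^j_m$ is an extension
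$$0\to B^j_\infty\to\mathcal R_m^j\to\mathcal P^{j-1}/\Omega^{j-1}\to0 .$$
Both outer terms are increasing unions with successive quotients $B\Omega^j$. Take $\mathcal R^j=\oplus_m\mathcal R^j_m$.
\end{proof}

Suppose that a map of quasi-compact smooth stacks is an isomorphism on $H^i(-,\Omega^*)$ for $i\le N$. By (\ref{cartier}) and Lemma \ref{R}, it is then an isomorphism on $H^i(-,B\Omega^j)$ and $H^i(-,\mathcal R^j)$ for $i<N-j$.

\begin{lemma}\label{null}
$\Phi^j(\Gr_{n,N}\times P)=0$ for every symmetric product $P$.
\end{lemma}

\begin{proof}
For a variety $Z$ with compactification $\overline Z$, let $\Phi^j_c(Z)$ be the fiber of $\Phi^j(\overline Z)\to\Phi^j(\overline Z-Z)$. By cdh descent, this is independent of $\overline Z$ and has localization triangles. Call $Z$ null if $\Phi_c^j(Z\times P)=0$ for all $j$. Null varieties have the following properties.

If two of a variety, a closed subvariety and its complement are null, so is the third. The target of a finite bijection with null source is null, since the map is an isomorphism over the strata of some stratification. A projective bundle $\mathbb P(V)$ over a null variety is null, since $V$ extends to some compactification. A torsor under $V$ has the form $\mathbb P(V')-\mathbb P(V)$, so affine bundles over null varieties are null. Symmetric products are null by Proposition \ref{sym}(a) and Lemma \ref{R}.

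We show that configuration spaces of the curves $C_q$ are null, by induction on the number of points. Such a space is the open stratum of $\prod\Sym^{n_i}C_{q_i}$, stratified by multiplicities. The other strata are configuration spaces, with fewer points, of the reduced loci $\{(m_1y,\dots,m_sy)\}\subset\prod\Sym^{m_i}C_{q_i}$. Each such locus is a curve $C_q$, where $q$ is the smallest $p$-part of a nonzero $m_iq_i$. This completes the induction. By (C1), configuration spaces of cells are null.

Next, allow factors $Q-Q'$ as well as cells, and induct on the total number of points in such factors. By (C3), $\Conf((Q-Q')^n,\dots)$ is open in $\Conf(Q^n,\dots)$. For $n>0$, the latter space and its other strata have fewer such points. So all these spaces are null. The lemma now follows from (C2) and Proposition \ref{cells}.
\end{proof}

For a presheaf of spaces $\mathcal Z$ on $k$-schemes of finite type, let $\Phi^j(\mathcal Z)$ be the homotopy limit of $\Phi^j(S)$ over all $S\to\mathcal Z$. Let $\Phi^j_{\textup{sm}}(\mathcal Z)$ be the limit over smooth $S$. For a variety $X$, let $X^{\gen}(S)$ be the set of maps to $X$ from domains in $C\times S$, up to shrinking the domain. The next lemma adapts the contractibility theorem of Gaitsgory \cite{Gai}, in the form given by Barlev \cite{Bar}.

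\begin{lemma}\label{contract}
For every smooth variety $S$, the map $\Phi^j(S)\to\Phi^j_{\textup{sm}}(S\times G^{\gen})$ is an isomorphism.
\end{lemma}

\begin{proof}
The functor $X\mapsto X^{\gen}$ preserves open covers and intersections. Covering $G$ by translates of the big cell, we may replace $G$ by a nonempty open subset $X\subset\mathbb P^d$.

Let $M_N=\mathbb P(H^0(C,\cO(Nx)))$. Let $M_N'\subset\mathbb P(H^0(C,\cO(Nx))^{d+1})$ be the open set of tuples which send the generic point of $C$ into $X$. Evaluating at many points shows that the codimension of its complement tends to infinity with $N$. A point of $X$ gives linear embeddings $M_N\to M_N'$. So $S\times M_N\to S\times M'_N$ is an isomorphism on $H^i(-,\Omega^*)$ in a range which tends to infinity. Put $M=\varinjlim M_N$ and $M'=\varinjlim M'_N$. Then $S\times M\to S\times M'$ is an isomorphism on $\Phi^j_{\textup{sm}}$, for every smooth $S$.

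Multiplication makes $M$ a commutative monoid acting on $M'$, and $M\to M'$ is equivariant. So the map of bar constructions $S\times(M/\!/M)\to S\times(M'/\!/M)$ is also an isomorphism on $\Phi^j_{\textup{sm}}$. The presheaf $M/\!/M$ is contractible. Over a local ring of a smooth variety, every point of $X^{\gen}$ lifts to $M'$, any two lifts have a common multiple, and $M$ acts freely. So the lifts form a directed set, and $M'/\!/M\to X^{\gen}$ is a Zariski local equivalence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Let $\Gr^{\gen}$ classify $G$-bundles with a trivialization on a domain. A family of $G$-bundles has a $B$-reduction \'etale locally on the base \cite{DS}. By Lemma \ref{domain}, $\Gr^{\gen}\to\Bun_G$ is therefore an \'etale locally trivial $G^{\gen}$-torsor on smooth schemes. By Lemma \ref{contract}, it is an isomorphism on $\Phi^j_{\textup{sm}}$.

The monoid $\coprod\Sym^nC$ acts on $\coprod\Gr_n$ by enlarging the divisor. Let $\mathcal Z$ be the bar construction. Locally on a smooth base, the divisors off which a given trivialization is defined form a nonempty directed set. So $\mathcal Z\to\Gr^{\gen}$ is an isomorphism on $\Phi^j_{\textup{sm}}$. On the other hand, $\Phi^j(\mathcal Z)$ is a limit of complexes $\Phi^j(\Gr_{n,N}\times P)$, because cdh sheaves ignore nilpotents. It vanishes by Lemma \ref{null}.

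The stack $\Bun_G$ is locally a quotient by $GL(m)$, so it has a smooth atlas which is surjective in the Zariski topology. Descent along this atlas gives $\Phi^j(\Bun_G)=\Phi^j_{\textup{sm}}(\Bun_G)$. Hence the isomorphism $\Phi^j_{\textup{sm}}(\Bun_G)\to\Phi^j_{\textup{sm}}(\mathcal Z)$ factors through $\Phi^j(\mathcal Z)=0$. We conclude that $H^*(\X,\mathcal R^j)=0$.

Suppose that $i$ is minimal with $H^i(\X,B\Omega^j)\ne0$. In degrees $\le i$ we may compute on a large quasi-compact open $U$, where cohomology commutes with filtered colimits. Lemma \ref{R} gives $H^{i-1}(U,\mathcal R^j/B\Omega^j)=0$. So $H^i(U,B\Omega^j)$ injects into $H^i(U,\mathcal R^j)=0$, a contradiction.

By (\ref{cartier}), the inclusions $Z\Omega^j\subset\Omega^j$ now induce isomorphisms on the cohomology of $\X$. So the map of filtered differential graded algebras $\oplus_jZ\Omega^j[-j]\to\Omega^\bullet$ induces an isomorphism on $E_1$ pages. Its source has zero differential. This gives both the degeneration and the ring isomorphism.
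\end{proof}

\section{$PGL(p)$}

Let $G=PGL(p)$, and let $C$ be any curve. Its $a$-number $a$ is the dimension of the kernel of Frobenius on $H^1(C,\cO)$. For a graded vector space $M$, let $\gamma(M)$ be the infimum of the $e\ge0$ such that $\sum_{i\le n}\dim M^i=O(n^e)$. For a complex, $\gamma$ refers to its cohomology.

\begin{theorem}\label{thmC}
There is a constant $c$, depending only on $p$, such that
$$g\le\gamma(H^*_{\dR}(\X))\le g+c,\qquad\gamma(H^*_{\Ho}(\X))\ge g+a$$
for every $C$ and every component $\X$. So the Hodge spectral sequence of $\X$ does not degenerate at $E_1$ if $a>c$.
\end{theorem}

Such curves exist for every $p$. Let $E$ be a supersingular elliptic curve, and let $C\subset E^m$ be a sufficiently ample complete intersection curve. Then $H^1(E^m,\cO)$ injects into $H^1(C,\cO)$, so $a\ge m$. The extra Hodge classes will come from bundles with infinitesimal automorphisms; compare the non-degeneration for $B\alpha_p$ in \cite{ABM}.

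Let $J$ be the Jacobian of $C$. Let $\mathcal Y$ be the stack of rank $p$ vector bundles of a suitable degree $d$, rigidified by the scalars. Then $\mathcal Y\to\X$ is a $J$-torsor, classified by a map $f:\X\to BJ$. The ring
$$H^*_{\Ho}(BJ)=H^*(BJ,\cO)\otimes\Sym(\operatorname{Lie}J)^*$$
is polynomial on $g+g$ generators of degree $2$. So $H^*_{\dR}(BJ)$ is polynomial on $H^2_{\dR}(BJ)=H^1_{\dR}(J)$, and it surjects onto $H^*(BJ,\cO)$.

\begin{lemma}\label{growthlower}
We have $\gamma(H^*_{\Ho}(\X))\ge g+a$ and $\gamma(H^*_{\dR}(\X))\ge g$.
\end{lemma}

\begin{proof}
Let $F:C'\to C$ be the relative Frobenius map with target $C$. Pullback by $F$ is the Verschiebung $J\to J'$. Its kernel $N$ has a Lie algebra of dimension $a$. Choose a line bundle $M$ on $C'$ such that $F_*M$ has degree $d$. The formula $F_*M\otimes L=F_*(M\otimes F^*L)$ makes $F_*M$ an $N$-fixed point of $\mathcal Y$. This gives a map $BN\to\X$ over $BJ$.

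The map $BN\to BJ$ has fiber $J'$, and so there is a multiplicative spectral sequence
$$H^*(BJ,\cO)\otimes\Lambda^*H^1(J',\cO)\Rightarrow H^*(BN,\cO).$$
The differential $H^1(J',\cO)\to H^2(BJ,\cO)=H^1(J,\cO)$ is pullback by the Verschiebung, which is zero. So the spectral sequence degenerates, and $H^*(BJ,\cO)$ injects into $H^*(BN,\cO)$. This proves the second inequality.

Hodge cohomology is the cohomology of the exterior powers of the cotangent complex. The map $L_{BN}\to(\operatorname{Lie}N)^*[-1]$ therefore gives a ring map
$$H^*_{\Ho}(BN)\to H^*(BN,\cO)\otimes\Sym(\operatorname{Lie}N)^*.$$
The image of $H^*_{\Ho}(BJ)$ in the target is a polynomial ring on $g+a$ generators. This proves the first inequality.
\end{proof}

From now on, $R\Gamma$ and $H^*$ of a stack refer to de Rham cohomology. The complex $R\Gamma(X)$ computes the cohomology of the crystalline structure sheaf, so it is an $E_\infty$-algebra. Its cohomology has Steenrod operations $P^i$, where $P^i$ means $Sq^{2i}$ if $p=2$ \cite{May,Sca}. They commute with suspension and satisfy the Cartan formula and the instability relations. The operation $P^0$ is the Frobenius map.

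Put $A=R\Gamma(BG)$, $A'=R\Gamma(BB)$ and $D=R\Gamma(\X)\otimes_Ak$, where $\X\to BG$ is restriction to $x$. All tensor products are derived.

\begin{lemma}\label{basechange}
Let $X'\to X$ be $BB\to BG$ or $\operatorname{Spec}k\to BJ$. For every smooth $k$-stack $Y$ with a map to $X$,
$$R\Gamma(Y)\otimes_{R\Gamma(X)}R\Gamma(X')\cong R\Gamma(Y\times_XX').$$
\end{lemma}

\begin{proof}
The map $X'\to X$ is smooth and proper, and its relative Hodge cohomology sheaves are trivial bundles. So the Hodge complex of $X'$ has a finite filtration by free modules over that of $X$, compatible with base change. This proves the analogous statement for Hodge cohomology. Since $H^0_{\Ho}(X)=k$ and $H^1_{\Ho}(X)=0$, the $j$th step of the Hodge filtration on the bar construction lies in degrees $\ge j/2$. So the filtrations on both sides are complete, and the lemma follows.
\end{proof}

\begin{lemma}\label{nilp}
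There is a basis $t_1,\dots,t_{2g}$ of $H^2(BJ)$ such that $t_1^p=\dots=t_g^p=0$ in $H^*(D)$.
\end{lemma}

\begin{proof}
Let $u\in H^3(BG)$ be the image under $\dlog$ of the universal Brauer class in $H^2(BG,\mathbb G_m)$. The point $x$ splits the derived pushforward of $\mathbb G_m$ along $C\times\X\to\X$ as $\mathbb G_m\oplus J[-1]\oplus\mathbb Z[-1]$. So, up to a class from $\X$, the Brauer class on $C\times\X$ is the pullback by $f$ of the class on $C\times BJ$ defined by the Poincar\'e bundle. The first Chern class of the Poincar\'e bundle is a nondegenerate tensor in $H^1(C)\otimes H^1(J)$. Hence, up to a class from $\X$, $u$ pulls back to $\sum\alpha_i\otimes t_i$ for bases $\alpha_i$ of $H^1(C)$ and $t_i$ of $H^2(BJ)$.

Frobenius has rank $g$ on $H^1(C)$, whatever the $a$-number is. Choose the basis so that $\alpha_{g+1},\dots,\alpha_{2g}$ span its kernel. By the Cartan formula, the $H^1(C)$-component of $P^1u$ on $C\times\X$ is
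\begin{equation}\label{P1}
\sum_{i=1}^gP^0(\alpha_i)\otimes t_i^p ,
\end{equation}
and these $P^0(\alpha_i)$ are linearly independent. We must show that (\ref{P1}) vanishes in $H^1(C)\otimes H^*(D)$.

Let $I$ be the fiber of the augmentation $R\Gamma(C)\to k$ given by $x$. The composite $A\to R\Gamma(C)\otimes D\to D$ factors through $k$, by the definition of $D$. So we get a map of non-unital algebras $\overline A\to I\otimes D$, where $\overline A$ is the augmentation ideal. In a minimal $A_\infty$-model of $I$, all products take values in $H^2(C)$. So $I$ maps to $H^1(C)[-1]$ with zero products. We obtain an $A_\infty$-map $\overline A\to H^1(C)[-1]\otimes D$, whose target has zero products. Such a map is the same as a chain map from the bar construction. Hence its effect on cohomology factors through the suspension
$$\sigma:H^n(\overline A)\to H^{n-1}(k\otimes_Ak).$$
Now $\sigma(P^1u)=P^1(\sigma u)=(\sigma u)^p$. So it suffices to show that every class in $H^2(k\otimes_Ak)$ has $p$th power zero.

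By Lemma \ref{basechange}, $k\otimes_Ak=R\Gamma(G/B)\otimes_{A'}k$. The ring $H^*(A')$ is polynomial on $H^2(A')$. The map $H^2(A')\to H^2(G/B)$ is the inclusion of the root lattice in the weight lattice, tensored with $k$. Its kernel and cokernel have dimension $1$. In total degree $2$, the Koszul homology of $H^*(G/B)$ consists of this cokernel and the exterior square of this kernel, which is zero. So $H^2(k\otimes_Ak)$ is spanned by the pullback of the hyperplane class under $G/B\to\mathbb P^{p-1}$. Its $p$th power is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
By Lemma \ref{growthlower}, only the upper bound remains. Let $\mathcal Y'\to\mathcal Y$ be the bundle of full flags at $x$. The line in the flag splits the gerbe of scalars. So $\mathcal Y'\times B\mathbb G_m$ is a flag bundle over a component of $\Bun_{GL(p)}$, and Theorem \ref{thmA} gives $\gamma(R\Gamma(\mathcal Y'))\le2p-1$.

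Write $M/t$ for the cone of $t$ on a module $M$. By Lemma \ref{basechange},
$$D/(t_1,\dots,t_{2g})=D\otimes_{R\Gamma(BJ)}k=R\Gamma(\mathcal Y)\otimes_Ak=R\Gamma(\mathcal Y')\otimes_{A'}k .$$
The last term is a finite Koszul complex on $R\Gamma(\mathcal Y')$, so it has $\gamma\le2p-1$.

For a bounded below $D$-module $M$, the long exact sequence gives $\gamma(M)\le\gamma(M/t_i)+1$. If $i\le g$, then $t_i^p$ acts by zero by Lemma \ref{nilp}. In that case $H^*(M)$ injects into $H^*(M/t_i^p)$, and so $\gamma(M)\le\gamma(M/t_i)$. It follows that $\gamma(D)\le g+2p-1$.

Since $H^0(A)=k$ and $H^1(A)=0$, the $A$-module $R\Gamma(\X)$ has a minimal semifree resolution with basis $H^*(D)$. So $\gamma(R\Gamma(\X))\le\gamma(A)+\gamma(D)$. Finally, $\gamma(A)$ is finite because $H^*_{\Ho}(BG)=H^*(G,\cO(\mathfrak g))$ is a finitely generated algebra \cite{TvdK}. Take $c=\gamma(A)+2p-1$.
\end{proof}

\begin{remark}
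The fibrations in the proof of Corollary \ref{top} show that $\gamma(H^*(\X_{\textup{top}},\mathbb F_p))$ is bounded independently of $g$. So for large $g$, de Rham cohomology of $\Bun_{PGL(p)}$ has a higher order of growth than singular cohomology. This holds even for ordinary curves.
\end{remark}

\end{document}
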